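# Exact capacity of the Gaussian dirty MAC and Z-interference channel above three bits, and dimension-free stability of the log-Sobolev inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the capacity region of the Gaussian multiple-access channel with state known at one encoder whenever the uninformed user's SNR is at least 64. We determine the capacity region of the weak Gaussian Z-interference channel whenever the interfered user's SINR is at least 63. For all other parameters, we determine the part of each region where that user sends at least 3 bits. The inequality behind both converses also answers in full a question of Eldan, Lehec and Shenfeld on the logarithmic Sobolev inequality.

Logarithms are natural, so 3 bits is $\log 8$. We write $\gamma_s=N(0,sI_n)$, $h$ for differential entropy, $D$ for relative entropy, and $J$ for the trace of the Fisher information matrix.

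## 1. Prior work and results

### 1.1 The dirty multiple-access channel

The channel is $Y=X_1+X_2+S+Z$, with independent i.i.d. $S\sim N(0,Q)$ and $Z\sim N(0,1)$. The users send independent messages with average powers $P_1,P_2$. Only encoder 2 knows the state sequence, noncausally. The case $R_2=0$ is the helper problem of Mallik and Koetter [3].

The best known inner bound is the generalized dirty-paper region of Kotagiri and Laneman [2]. Philosof et al. [4] attained it with lattices. Sun et al. [5] found the helper capacity in certain parameter ranges. Yang, Liang, Shamai and Poor [6] found the sum capacity and the corner points. They obtained the whole region when the helper capacity equals the sum capacity, which never happens if $P_2\ge P_1$.

Let $\mathcal G$ be the set of nonnegative pairs satisfying
$$
\begin{aligned}
R_1&\le\tfrac12\log\big(1+P_1(1-\xi_3^2)\big),\\
R_2&\le\tfrac12\log\big(|w|^2\xi_1^2\big),\\
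R_1+R_2&\le\tfrac12\log\big((|w|^2+P_1)\xi_1^2\big)
\end{aligned}\tag{1}
$$
for some $w=(\sqrt Q+s_1,s_2,1)$ with $s_1^2+s_2^2\le P_2$ and some unit vector $\xi\perp w$. This is a parametrization of generalized dirty-paper coding.

**Theorem A.** Let $P_1,P_2,Q>0$. If $P_1\ge64$, the capacity region is $\mathcal G$. For all parameters, a pair with $R_1\ge\log 8$ lies in the capacity region if and only if it lies in $\mathcal G$.

### 1.2 The Z-interference channel

The channel is $Y_1=X_1+aX_2+Z_1$, $Y_2=X_2+Z_2$, with unit Gaussian noises, powers $P_1,P_2$, and $0<a<1$.

The sum capacity follows from Sato and Costa [8]. Polyanskiy and Wu [9] proved Costa's corner point. The region is known to within half a bit [10], and Gohari, Nair and Ng [11] improved the outer bounds. Liu [12] records that the full region, and even its slope at Costa's corner, remained open. A recent preprint [19] announces a general Gaussian-signalling description of multiuser capacity regions; I have not verified it and do not use it.

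Let $\mathcal H$ be the Gaussian Han–Kobayashi region [7] without time sharing. It consists of the nonnegative pairs such that $R_2\le\frac12\log(1+P_2)$ and, for some $p\in[0,P_2]$,
$$
R_1\le\tfrac12\log\Big(1+\frac{P_1}{1+a^2p}\Big),\qquad
R_1+R_2\le\tfrac12\log\frac{(1+p)(1+P_1+a^2P_2)}{1+a^2p}.\tag{2}
$$

**Theorem B.** If $P_1\ge63(1+a^2P_2)$, the capacity region is $\mathcal H$. For all parameters, a pair with $R_1\ge\log8$ lies in the capacity region if and only if it lies in $\mathcal H$. In particular, for $P_1>63$ the slope at Costa's corner is
$$\frac{dR_2}{dR_1}=-\frac{1+P_1-a^2}{a^2P_1}.$$

### 1.3 The logarithmic Sobolev inequality

Let $V\sim\mu$ on $\mathbb R^n$ have finite second moment and finite Fisher information. Its deficit in the Gaussian log-Sobolev inequality is
$$\delta(\mu)=\tfrac12(J(V)-n)+h(V)-\tfrac n2\log(2\pi e)\ge0.$$

Eldan, Lehec and Shenfeld [13] proved that $W_2^3(\mu,\lambda*\gamma_1)\le15\sqrt n\,\delta(\mu)$ for some probability measure $\lambda$. Mikulincer [14] gave a dimension-dependent version in relative entropy. Question 7 of [13] asks for the following dimension-free statement.

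**Theorem C.** There is a universal constant $C$ such that every such $\mu$ admits a discrete probability measure $p$ with
$$H(p)\le C\delta(\mu),\qquad W_2^2(\mu,p*\gamma_1)\le C\delta(\mu).$$
Moreover, $D(\mu\|\lambda*\gamma_1)\le129\,\delta(\mu)$ for some probability measure $\lambda$.

### 1.4 Method

The dirty MAC is related to the treatment of an informed relay by Zaidi, Kotagiri, Laneman and Vandendorpe [1]. Their informed terminal helps the uninformed one by partial state cancellation and dirty-paper coding. Their converse uses the independence of the uninformed input and the state to extract a rate penalty. It then reduces to the positivity of a small covariance matrix.

Our converse for Theorem A uses the covariance matrix of *estimation errors*, an object used for state amplification in [15]. One entry of this matrix gives a similar penalty, and another gives a Fisher information. What remains is to bound the uninformed user's rate by that Fisher information, for an arbitrary codebook. Define
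$$\Gamma(x)=\min_{L\ge64}\ \tfrac12\Big(\log L-1+\frac{1+x}L\Big).$$
This function is concave and strictly increasing. It equals $\frac12\log(1+x)$ for $x\ge63$, so $\Gamma(63)=\log8$.

**Theorem D.** If $X,V\in\mathbb R^n$ are independent, $E|X|^2\le nP$ and $J(V)<\infty$, then
$$I(X;X+V)\le n\,\Gamma\big(PJ(V)/n\big).$$

**What is not proved.** Theorem C is unrestricted, but Theorems A and B leave a low-rate regime open. The constant 63 is not optimized. Some threshold is necessary in Theorem D: Gaussians using a fraction $\theta$ of the coordinates approach the rate $\frac\theta2\log(1+x/\theta^2)$, which exceeds $\frac12\log(1+x)$ for some $\theta<1$ when $0<x<3.92$.

## 2. An inequality on the torus

Fix $L\ge64$ and set
$$j=1/L,\qquad \nu=1-j,\qquad \kappa=j/\nu\le1/63.$$
Let $\mu$ be a density with finite Fisher information $J$ on $\mathbb T_\ell=\mathbb R^n/\ell\mathbb Z^n$. Define
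$$\Psi(\mu)=\min_q D(\mu\|q*\gamma_L)-\frac\nu2J-n\Big(\frac12\log L-\nu\Big),$$
where $q$ ranges over probability measures on $\mathbb T_\ell$.

**Proposition.** $\Psi(\mu)\le0$ for all $n$, $\ell$ and $\mu$.

Lemma 1 bounds $\Psi$ by a distortion minus an integral of conditional variances. Such integrals represent the log-Sobolev deficit in [13]. Lemma 2 shows that at a penalized maximizer of $\Psi$, the variances outweigh the distortion.

### 2.1 Heat flow

Let $T\sim\mu$, and put $\rho=-\nabla\log\mu$ and $m=n-J$. For smooth periodic vector fields $k$ we have $E[\rho\cdot k]=E\operatorname{div}k$.

Let $Z_t\sim\gamma_t$ be independent of everything else, and let $T_t=T+Z_t$. Its score $\rho_t$ and Fisher information $J_t$ satisfy the standard identities
$$\rho_t(T_t)=E[\rho(T)\mid T_t]=\frac1tE[Z_t\mid T_t],\qquad h(T_t)-h(T)=\frac12\int_0^tJ_s\,ds.$$
In particular $J_t\le\min(J,n/t)$. Put
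$$A_t=\rho(T)+Z_t,\qquad v(t)=E\big|A_t-E[A_t\mid T_t]\big|^2.$$
Since $E[A_t\mid T_t]=(1+t)\rho_t(T_t)$ and $E|A_t|^2=J+tn$,
$$(1+t)^2J_t=(1+t)n-m-v(t).\tag3$$

### 2.2 The best Gaussian mixture

A minimizing $q$ exists by weak compactness, and it is unique. Indeed, strict concavity of the logarithm determines $q*\gamma_L$ on a set of positive measure. Analyticity then determines it everywhere, and its Fourier coefficients determine $q$.

Let $\tilde q$ be the periodic lift of $q$ to $\mathbb R^n$. For $\alpha>0$ define the smooth periodic function
$$\Phi_\alpha(y)=-\log\int e^{-\alpha|y-u|^2/2}\,\tilde q(du).$$
Thus $q*\gamma_{1/\alpha}=(\alpha/2\pi)^{n/2}e^{-\Phi_\alpha}$. Let $b_\alpha(y)$ and $C_\alpha(y)$ be the mean and covariance of $y-u$ under the probability measure proportional to $e^{-\alpha|y-u|^2/2}\tilde q(du)$. Differentiation gives
$$\nabla\Phi_\alpha=\alpha b_\alpha,\qquad \nabla b_\alpha=I-\alpha C_\alpha,\qquad 2\partial_\alpha\Phi_\alpha=|b_\alpha|^2+\operatorname{tr}C_\alpha.\tag4$$
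Write $\sigma=1+t$ and evaluate all functions at $T_t$. Expanding the square, integrating by parts and using (3), we get
$$2E\,\partial_\alpha\Phi_\alpha=E|b_\alpha-\sigma\rho_t|^2+(1-2\sigma\alpha)E\operatorname{tr}C_\alpha+\sigma n+m+v(t).\tag5$$

Next we use the usual optimality condition of rate-distortion theory. Put $f=\mu/(q*\gamma_L)$ and $F=f*\gamma_L$. Perturbing $q$ towards a point mass shows that $F\le1$. Since $\int F\,dq=1$, we have $F=1$ $q$-almost everywhere.

Let $(U,B)\in\mathbb T_\ell\times\mathbb R^n$ have the law
$$q(du)\,\gamma_L(b)f(u+b)\,db.$$
Then $U\sim q$ and $U+B\sim\mu$, so we may take $T=U+B$. Given $T$, the vector $B$ has mean $b_j(T)$ and covariance $C_j(T)$. Also $\Delta F\le0$ at the maxima of $F$, which gives
$$E|B|^2\le nL.\tag6$$

Define
$$\zeta=b_j-\rho,\qquad c=E\operatorname{tr}C_j(T),\qquad d=E|\zeta(T)|^2+(1-2j)c\ge0,$$
$$\eta=h(B\mid U)-\tfrac n2\log(2\pi e).$$
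By (5) at $t=0$,
$$E|B|^2=n+m+d.\tag7$$

Apply data processing under $(u,b)\mapsto u+b$ to the law of $(U,B+Z_t)$ and the reference measure $q\otimes\gamma_{1/\alpha}$. This yields
$$E\Phi_\alpha(T_t)-h(T_t)\le\frac\alpha2\big((1+t)n+m+d\big)-h(B+Z_t\mid U).\tag8$$
Equality holds at $(t,\alpha)=(0,j)$, because there the likelihood ratio is $f(T)$. Substituting this equality into the definition of $\Psi$ gives
$$2\Psi=m+jd-2\eta.\tag9$$

### 2.3 An upper bound on $\Psi$

**Lemma 1.** For every smooth positive $\mu$,
$$\frac95\Psi(\mu)\le1.15\,jd-\int_0^9\frac{v(t)}{(1+t)^2}\,dt.$$

*Proof.* For $0\le t\le9$, let $\alpha(t)$ be the smaller root of
$$\alpha-(1+t)\alpha^2=j\nu.$$
The roots are real and distinct because $40j\nu<1$. We have $\alpha(0)=j$, $\alpha'>0$, and
$$\alpha'\,\big(1-2(1+t)\alpha\big)=\alpha^2.$$
Also $\bar\alpha:=\alpha(9)\le5j/4$, because $\frac54j-10(\frac54j)^2\ge j\nu$ for $j\le2/117$.

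Keep $q$ fixed. By the heat equation, (4) and (5),
$$
\begin{aligned}
\frac d{dt}E\Phi_{\alpha(t)}(T_t)
&=\frac{\alpha n}2-\frac{\alpha^2}2E\operatorname{tr}C_\alpha+\alpha'E\,\partial_\alpha\Phi_\alpha\\
&\ge\frac{\alpha n}2+\frac{\alpha'}2\big((1+t)n+m\big).
\end{aligned}
$$
Here the covariance terms cancel by the choice of $\alpha(t)$, and two nonnegative terms were dropped. The last expression is the derivative of $\frac\alpha2((1+t)n+m)$. Hence
$$E\Phi_{\bar\alpha}(T_9)-E\Phi_j(T)\ge\frac{\bar\alpha}2(10n+m)-\frac j2(n+m).$$
Combine this with (8) at $(9,\bar\alpha)$ and the equality at $(0,j)$:
$$h(B+Z_9\mid U)-h(B\mid U)\le h(T_9)-h(T)+\frac{\bar\alpha-j}2\,d.\tag{10}$$

The entropy power inequality states that $h(\sqrt\theta X+\sqrt{1-\theta}X')\ge\theta h(X)+(1-\theta)h(X')$ for independent $X,X'$. Applied conditionally on $U$ with $\theta=1/10$, it shows that the left side of (10) is at least $\frac n2\log10-\frac9{10}\eta$. By (3),
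$$h(T_9)-h(T)=\frac n2\log10-\frac9{20}m-\frac12\int_0^9\frac{v(t)}{(1+t)^2}dt.$$
Therefore
$$\frac9{10}(m-2\eta)\le\frac j4d-\int_0^9\frac{v(t)}{(1+t)^2}dt.$$
Add $\frac9{10}jd$ to both sides and use (9). ∎

### 2.4 The maximizer

**Lemma 2.** Fix $\ell_0,\varepsilon>0$. The functional $\Psi(\mu)-\varepsilon\log(\ell/\ell_0)$ attains its maximum over all $\ell\ge\ell_0$ and all densities $\mu$ on $\mathbb T_\ell$ with finite Fisher information. A maximizing density is smooth and positive, and satisfies
$$v(t)\ge(\kappa t-\kappa^2t^2)\,d-\varepsilon t/\nu\qquad(t>0).\tag{11}$$

*Proof.*

**Existence.** Take as a competitor for $q$ the law of $T_L$. Data processing for the pair $(T_L,-Z_L)$ gives
$$\min_qD(\mu\|q*\gamma_L)\le I(T_L;Z_L)=\frac12\int_0^LJ_t\,dt\le\frac J4+\frac n2\log(2L).$$
Thus $\Psi\le2n-J/5$, and both $\ell$ and $J$ are bounded along a maximizing sequence. With $\psi=\sqrt\mu$,
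$$\Psi=\int\psi^2\log\psi^2+\min_q\int\psi^2\Phi_j-2\nu\int|\nabla\psi|^2+\text{const}.$$
Rescale to the unit torus. Along a subsequence, $\ell$ converges, and $\psi$ converges weakly in $H^1$ and strongly in $L^r$ for some $r>2$. The first term then converges. So does the second, because $\Phi_j$ is jointly continuous in $(\ell,q,y)$ on a compact set. The third is upper semicontinuous. Hence a maximizer exists.

**Regularity.** We argue as for log-Sobolev extremals [16]. Since the minimizing $q$ is unique, Danskin's envelope theorem lets us hold it fixed when computing first variations. So, weakly,
$$-2\nu\Delta\psi=(\log\psi^2+\Phi_j-\lambda_0)\psi\tag{12}$$
for a constant $\lambda_0$. The right side is $O(1+\psi^{1+s})$ for every $s>0$. Elliptic bootstrapping therefore gives $\psi\in W^{2,r}$ for all finite $r$.

Vázquez's maximum principle [17] says that a nonzero $\psi\ge0$ is strictly positive if $\Delta\psi\le\beta(\psi)$ wherever $\psi$ is small. It requires $\beta$ to be continuous and nondecreasing near $0$, with $\beta(0)=0$ and $\int_0(s\beta(s))^{-1/2}ds=\infty$. By (12) it applies with $\beta(s)$ a constant multiple of $s\log(1/s)$. Thus $\psi>0$, and elliptic regularity makes $\psi$ smooth.

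**Variation of the density.** Divide (12) by $\psi$:
$$\log\mu+\Phi_j+\nu\big(\tfrac12|\rho|^2-\operatorname{div}\rho\big)=\lambda_0.$$
Let $M=I-\nabla\rho$, a symmetric matrix field. Taking the gradient gives $M\rho-\operatorname{div}M=\kappa\zeta$. Equivalently, for every smooth periodic vector field $k$,
$$\kappa E[\zeta\cdot k]=E\langle M,\nabla k\rangle,\tag{13}$$
with all functions evaluated at $T$.

Put $\mathcal M=E\|M\|_{\rm HS}^2$. We have $E\operatorname{tr}M=m$ and, by (4), $E[\zeta\cdot\rho]=m-jc$. Taking $k=\rho$ in (13) gives
$$\kappa E[\zeta\cdot\rho]=m-\mathcal M,\qquad\text{that is,}\qquad \nu\mathcal M=(1-2j)m+j^2c.\tag{14}$$

**Variation of the torus.** Dilate the torus, $T$ and $q$ by a factor $r\ge1$. Then $E\Phi_j(T)$ becomes $E\Phi_{jr^2}(T)$, the entropy increases by $n\log r$, and $J$ becomes $J/r^2$. Maximality at $r=1$, with Danskin's theorem and (7), gives
$$\varepsilon\ge jE|B|^2-n+\nu J=jd-(1-2j)m.$$
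Together with (14), this yields
$$\mathcal M\ge\kappa d-\varepsilon/\nu.\tag{15}$$

**The variance bound.** Define
$$\chi=\kappa\zeta(T)-M(T)Z_t/t.$$
Let $k$ be a smooth periodic field. By (13) applied to translates of $k$, we have $\kappa E[\zeta(T)\cdot k(T_t)]=E\langle M(T),\nabla k(T_t)\rangle$. Gaussian integration by parts gives the same value for $E[M(T)Z_t\cdot k(T_t)]/t$. Hence $E[\chi\mid T_t]=0$.

By independence of $T$ and $Z_t$, and by (14),
$$E[\chi\cdot A_t]=(m-\mathcal M)-m=-\mathcal M,\qquad E|\chi|^2=\kappa^2E|\zeta|^2+\mathcal M/t.$$
Consequently
$$0\le E\big|A_t-E[A_t\mid T_t]+t\chi\big|^2=v(t)-t\mathcal M+t^2\kappa^2E|\zeta|^2.$$
Now (15) and $E|\zeta|^2\le d$ give (11). ∎

### 2.5 Proof of the Proposition

We have
$$\int_0^9\frac{t\,dt}{(1+t)^2}=\log10-0.9\in(1.40,1.41),\qquad \int_0^9\frac{t^2\,dt}{(1+t)^2}=9.9-2\log10<5.30.$$
At the maximizer of Lemma 2, it follows that
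$$\int_0^9\frac{v(t)}{(1+t)^2}dt\ge\Big(1.40-\frac{5.30}{63}\Big)\kappa d-1.5\varepsilon\ge1.3\,jd-1.5\varepsilon.$$
Lemma 1 then gives $\Psi\le\varepsilon$ at the maximizer. By maximality, $\Psi(\mu)\le\varepsilon$ for every $\mu$ on $\mathbb T_{\ell_0}$. Since $\varepsilon$ and $\ell_0$ are arbitrary, the Proposition follows. ∎

## 3. Proof of Theorem D

Center $X$, and rescale $X$ and $V$ together so that $J(V)=n$. Then $E|X|^2\le nx$, where $x$ is the original value of $PJ(V)/n$.

Let $T=V\bmod\ell$, with density $\mu$. Its score is a conditional expectation of the score of $V$, so $J(T)\le n$. Fix $L\ge64$, let $q$ be the minimizer for $\mu$, and put $g=-\log(q*\gamma_L)$. By (4), $\nabla^2g\preceq jI$. Since $X$ is centered and independent of $T$,
$$h(T+X)\le Eg(T+X)\le Eg(T)+\frac j2nx.$$
By the Proposition,
$$I(X;T+X)\le D(\mu\|q*\gamma_L)+\frac j2nx\le\frac n2\Big(\log L-1+\frac{1+x}L\Big).$$
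Take $\ell=2^k$. The $\sigma$-fields generated by $(X+V)\bmod2^k$ increase to that of $X+V$, so the left side tends to $I(X;X+V)$. Finally, minimize over $L$. ∎

## 4. Proof of Theorem A

For given $w$, let $\xi^*$ be the normalized projection of $e_1=(1,0,0)$ onto $w^\perp$. It maximizes $\xi_1^2$ among unit vectors in $w^\perp$, and
$$|w|^2(\xi_1^*)^2=1+s_2^2,\qquad \xi_2^*=s_2\xi_3^*.\tag{16}$$

### Achievability

By [2], if $X_1$ is independent of $(U,X_2,S)$, the capacity region contains the closure of the set of nonnegative pairs with
$$
\begin{gathered}
R_1<I(X_1;Y\mid U),\qquad R_2<I(U;Y\mid X_1)-I(U;S),\\
R_1+R_2<I(U,X_1;Y)-I(U;S).
\end{gathered}
$$
Take $X_1\sim N(0,P_1)$ and independent standard normals $G_1,G_2,Z$. Set
$$S=\sqrt QG_1,\qquad X_2=s_1G_1+s_2G_2,\qquad U=\xi_1G_2-\xi_2G_1,\qquad V=X_2+S+Z.$$
Note that (1) forces $\xi_1\neq0$. The covariance of $(G_1,G_2,Z)$ given $(U,V)$ is $\xi\xi^{\mathsf T}$. Hence
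$$\operatorname{Var}(V\mid U)=\frac1{1-\xi_3^2},\qquad h(V\mid U)+I(U;S)=h(Z)+I(S;U,V)=h(Z)-\tfrac12\log\xi_1^2.$$
Since $\operatorname{Var}V=|w|^2$, the three bounds are those of (1).

It remains to treat the boundary case $|w|^2\xi_1^2=1$. If $s_2\ne0$, rotate $\xi$ slightly towards $\pm\xi^*$ and take a limit. If $s_2=0$, then (1) forces $R_2=0$ and $R_1\le\frac12\log(1+P_1/|w|^2)$, which is achieved by treating $V$ as noise.

### Converse

Consider codes of length $n$ with messages $W_1,W_2$ and vanishing error probability. All signals are now $n$-vectors. Put $V=X_2+S+Z$. Since $X_1$ is independent of $(W_2,S,V)$, Fano's inequality gives, up to $o(n)$,
$$
\begin{aligned}
nR_1&\le I(X_1;X_1+V\mid W_2),\\
nR_2&\le h(V)-h(V\mid W_2),\\
n(R_1+R_2)&\le h(Y)-h(V\mid W_2).
\end{aligned}
$$
Moreover,
$$h(V\mid W_2)=h(Z)+I(S;V,W_2).$$
The last term is the counterpart of the rate penalty in [1].

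**The error covariance matrix.** Use the inner product $\frac1nE[A\cdot A']$ on random vectors. Put $G_1=S/\sqrt Q$ and $G_3=Z$. Write $X_2=s_1G_1+s_2G_2$ with $G_1,G_2,G_3$ orthonormal. If $s_2=0$, take $G_2$ to be an independent standard Gaussian vector. Then $s_1^2+s_2^2\le P_2$ and $V=\sum_iw_iG_i$.

Let $K$ be the $3\times3$ Gram matrix of the errors $G_i-E[G_i\mid V,W_2]$. Then
$$0\preceq K\preceq I,\qquad Kw=0.$$
The Gaussian maximum-entropy bound gives
$$I(S;V,W_2)\ge-\tfrac n2\log K_{11},$$
$$h(V)\le\tfrac n2\log(2\pi e|w|^2),\qquad h(Y)\le\tfrac n2\log\big(2\pi e(|w|^2+P_1)\big).$$
The score of $V$ given $W_2$ is $E[Z\mid V,W_2]$. The average conditional Fisher information is therefore $n(1-K_{33})$.

Apply Theorem D for each value of $W_2$ and use the concavity of $\Gamma$. Passing to a subsequence along which $(w,K)$ converges, we obtain
$$
\begin{aligned}
R_1&\le\Gamma\big(P_1(1-K_{33})\big),\\
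R_2&\le\tfrac12\log(|w|^2K_{11}),\\
R_1+R_2&\le\tfrac12\log\big((|w|^2+P_1)K_{11}\big).
\end{aligned}\tag{17}
$$
In particular $K_{11}>0$.

**Reduction to rank one.** Let $\xi^0=Ke_1/\sqrt{K_{11}}$. By Cauchy–Schwarz, $\xi^0(\xi^0)^{\mathsf T}\preceq K$. Thus
$$\xi^0\perp w,\qquad|\xi^0|\le1,\qquad\xi_1^0=\sqrt{K_{11}},\qquad(\xi_3^0)^2\le K_{33}.$$
Choose a nonzero $z\perp w$ with $z_3=0$ and $z_1\ge0$. Move from $\xi^0$ in direction $z$ until the norm is 1. The resulting unit vector $\xi\perp w$ has $\xi_1^2\ge K_{11}$ and $\xi_3^2\le K_{33}$. So (17) holds with $K$ replaced by $\xi\xi^{\mathsf T}$.

**The case $R_1\ge\log8$.** The argument of $\Gamma$ must be at least 63, so (17) becomes (1).

**The case $R_1<\log8$ and $P_1\ge64$.** Use $\xi^*$. The last two inequalities of (1) hold because $(\xi_1^*)^2\ge\xi_1^2$. If $P_1(\xi_3^*)^2\le1$, the first bound in (1) is at least $\frac12\log P_1\ge\log8$, so it holds. Otherwise (16) gives $s_2^2\le P_1(\xi_2^*)^2$, and
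$$(|w|^2+P_1)(\xi_1^*)^2=1+s_2^2+P_1(\xi_1^*)^2\le1+P_1\big(1-(\xi_3^*)^2\big).$$
The first inequality of (1) then follows from the third. ∎

## 5. Proof of Theorem B

The region $\mathcal H$ is achievable by [7], with private power $p$ at transmitter 2.

For the converse, take a code of length $n$ and put $V=aX_2+Z_1$. Gaussian smoothing and the Cramér–Rao inequality give $1\le n/J(V)\le1+a^2P_2$. Define $p\in[0,P_2]$ by $n/J(V)=1+a^2p$. By Fano's inequality and Theorem D, up to $o(n)$,
$$nR_1\le h(Y_1)-h(V)\le n\,\Gamma\Big(\frac{P_1}{1+a^2p}\Big),\qquad nR_2\le h(aY_2)-\tfrac n2\log(2\pi ea^2).$$
The second inequality implies $R_2\le\frac12\log(1+P_2)$.

Let $V_t$ be $aY_2$ plus independent $\gamma_t$ noise, so that $V_{1-a^2}$ has the law of $V$. Stam's inequality states that $1/J(A+A')\ge1/J(A)+1/J(A')$ for independent $A,A'$. It gives
$$n/J(V_t)\le a^2(1+p)+t\qquad(0\le t\le1-a^2).$$
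Therefore
$$h(V)-h(aY_2)=\frac12\int_0^{1-a^2}J(V_t)\,dt\ge\frac n2\log\frac{1+a^2p}{a^2(1+p)}.$$
Add the two Fano bounds and use $h(Y_1)\le\frac n2\log(2\pi e(1+P_1+a^2P_2))$. Along a subsequence on which $p$ converges, this yields the sum-rate inequality in (2).

If $R_1\ge\log8$ or $P_1\ge63(1+a^2P_2)$, the argument of $\Gamma$ is at least 63. This gives the first inequality in (2).

For $P_1>63$, the boundary near Costa's corner is therefore given by equality in both parts of (2), with $p$ near $0$. Differentiating at $p=0$ gives the stated slope. ∎

## 6. Proof of Theorem C

Write $\delta=\delta(\mu)$. If $\delta=0$, then $\mu$ is a translate of $\gamma_1$ by Carlen [18]. So assume $\delta>0$.

### A mixture with small mutual information

Take $L=64$ and $T=V\bmod\ell$. Construct $(U,B)$ as in §2.2, conditionally independent of $V$ given $T$. Put $U'=V-B\in\mathbb R^n$, and let $\lambda$ be its law.

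Knowing $U'$ is equivalent to knowing $U$ and the integer vector $N$ nearest to $U'/\ell$. We have $|N|\le2|U'|/\ell$, and $E|U'|^2$ is bounded in $\ell$ by (6). So $E|N|^2\to0$, and hence $H(N)\to0$, as $\ell\to\infty$. Fix $\ell$ with $H(N)\le\delta$. Then
$$h(B\mid U')\ge h(B\mid U)-\delta.$$

Since $J(T)\le J(V)$, we have $h(V)-\frac n2\log(2\pi e)\le\delta+m/2$. The Proposition and (9) give $\eta\ge(m+jd)/2$. Therefore
$$0\le I(V;U')=h(V)-h(B\mid U')\le2\delta-jd/2.$$
Thus $I(V;U')\le2\delta$ and $d\le256\delta$. By (7),
$$E\,D(P_{B\mid U'}\|\gamma_1)\le\tfrac12(m+d)-\eta+\delta\le129\delta.$$
Convexity gives $D(\mu\|\lambda*\gamma_1)\le129\delta$. Talagrand's inequality $W_2^2(\cdot,\gamma_1)\le2D(\cdot\|\gamma_1)$, applied conditionally on $U'$, gives
$$W_2^2(\mu,\lambda*\gamma_1)\le258\delta.\tag{18}$$

### Discretizing the mixing measure

Let $A=V-b_j(T)$. Then $E|A-U'|^2=c\le265\delta$ and $I(A;U')\le2\delta$. Define
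$$r(a)=-\log\int e^{-|a-u|^2}\lambda(du)\ge0.$$
The Gibbs variational principle gives
$$Er(A)\le I(A;U')+E|A-U'|^2\le\theta:=267\delta.$$
It suffices to find a discrete $A'$ with $H(A')+E|A-A'|^2=O(\theta)$, where all implied constants are universal. The law $p$ of $A'$ then satisfies Theorem C, by (18) and the triangle inequality.

Choose $u_0$ with $r(u_0)\le\theta$, and draw $u_1,u_2,\ldots$ independently from $\lambda$. Put $s=\min(\theta,1/2)$, $\pi_0=1-s$, and $\pi_k=s/(2k^2)$ for $k\ge1$. Define
$$\varphi(a)=\min_{k\ge0}\big\{\log(1/\pi_k)+|a-u_k|^2\big\}.$$
Fix the points $(u_k)$, and let $A'$ be the minimizing point for $a=A$. Since $\sum\pi_k\le1$, we have $H(A')+E|A-A'|^2\le E\varphi(A)$. So it is enough to prove, for every $a$, that
$$E_{(u_k)}\varphi(a)=O(r(a)+\theta).\tag{19}$$

The ball $\{u:|u-a|^2\le r(a)+1\}$ has $\lambda$-mass at least $e^{-r(a)}/2$. The first index $k\ge1$ with $u_k$ in this ball therefore satisfies $E\log k\le r(a)+\log2$. Hence
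$$E_{(u_k)}\varphi(a)\le\log(1/s)+3r(a)+4.\tag{20}$$
This proves (19) when $\theta\ge e^{-3}$.

Now suppose $\theta<e^{-3}$, so that $s=\theta$. Put $x=|a-u_0|$. The choice $k=0$ gives $\varphi(a)\le2\theta+x^2$. From $\min(y,1)\le2(1-e^{-y})$ we get
$$\int\min(|u-u_0|^2,1)\,d\lambda\le2\theta,\qquad\int\min(|u-a|^2,1)\,d\lambda\le2r(a).$$
It follows that $\min(x^2,1)\le4(r(a)+\theta)$, which proves (19) for $x\le3$.

For $x>3$, splitting at $|u-u_0|=1$ gives $e^{-r(a)}\le e^{-(x-1)^2}+2\theta$. There are two cases.

- If the first term is the larger, then $r(a)\ge(x-1)^2-\log2\ge x^2/3$. The choice $k=0$ proves (19).
- Otherwise $r(a)\ge\log\frac1{4\theta}\ge\frac12\log\frac1\theta\ge\frac32$. Then the right side of (20) is at most $8r(a)$.

This proves (19) in all cases. ∎
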